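\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\one}{\mathbf{1}}

\title{Spectral Gaps and Uniform Convergence for Planar Spin Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Glauber dynamics for a lattice spin system may converge exponentially fast in $L^2$ of a Gibbs measure, or uniformly over all initial configurations. The second property implies the first. The converse is known in dimension one, and in higher dimensions when the spectral gap is assumed to be uniform over finite volumes and boundary conditions. We prove it in dimension two with no such assumption. For every bounded finite range interaction on $\Z^2$ with finitely many spin values, a Poincar\'e inequality for a single infinite volume Gibbs measure implies uniqueness and exponential weak mixing. Neither monotonicity nor translation invariance is needed. It follows that for every planar stochastic Ising model, a spectral gap, weak mixing, the logarithmic Sobolev inequality and uniform exponential ergodicity are equivalent. We also deduce that no planar Gibbs measure has a spectral gap at phase coexistence, and that a uniform gap for one sequence of boundary conditions gives a uniform logarithmic Sobolev inequality for all of them.
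\end{abstract}

\section{Introduction}

There are two classical ways to say that a spin system relaxes quickly. The first is that the dynamics has a \emph{spectral gap} in $L^2(\mu)$ for a Gibbs measure $\mu$. The second is that it is \emph{uniformly exponentially ergodic}: local observables converge at an exponential rate from every initial configuration. The comparison of these notions goes back to Holley and Stroock \cite{HS76,HS89}. Uniform convergence gives a gap by the spectral theorem, and in dimension one both always hold \cite{H85,HS89}.

In higher dimensions it is not clear that a gap says anything about the worst case. It is a property of $\mu$ alone, and a second Gibbs measure would be singular with respect to $\mu$. The known equivalence theorems avoid this difficulty by assuming a gap uniformly over finite volumes and boundary conditions \cite{SZ92,LY93,MO2}. To our knowledge, whether the gap of one infinite volume measure suffices has remained open in every dimension $d\ge2$, even for attractive systems. In this paper we show that it suffices for $d=2$ (Theorems \ref{main} and \ref{equiv}).

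\subsection{Rings and Droplets}

A gap implies that most configurations on a ring of radius $R$ are \emph{good}, in the sense that they leave the centre of the ring in equilibrium. The exceptions have probability $e^{-cR}$. On the other hand, any boundary condition can be imposed on the ring at a cost $e^{-CR}$. These exponents have the same order, but $c$ is in general much smaller than $C$. The problem is to show that every boundary condition leads into the good set anyway.

We do this by constructing an order parameter with very small Dirichlet energy. It measures the distance from the good set, averaged over $K$ scales. A spin flip can affect the order parameter at a given scale only near a good ring, and the centre of a good ring is in equilibrium at all smaller scales. A typical site therefore feels only a bounded number of the $K$ scales. The Poincar\'e inequality then shows that a droplet of another phase with diameter $L$ has probability at most $e^{-c\sqrt K L}$. For large $K$ this is less than the cost of creating the droplet.

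This shows that the influence of the boundary is small on average, with no rate. The rest of the proof obtains an exponential rate through a sequence of couplings.

\subsection{Related Literature}

\subsubsection{Equivalence of Mixing Conditions}

Dobrushin and Shlosman \cite{DS85} gave a finite volume criterion for uniqueness, and Aizenman and Holley \cite{AH87} related it to the dynamics. Stroock and Zegarli\'nski \cite{SZ92}, Lu and Yau \cite{LY93} and Martinelli and Olivieri \cite{MO2} connected strong spatial mixing with finite volume Poincar\'e and logarithmic Sobolev inequalities; see \cite{M99} for a survey. For attractive systems, weak mixing already implies uniform exponential ergodicity \cite{MO1}.

The closest earlier result is that of Martinelli, Olivieri and Schonmann \cite{MOS}, who proved that on $\Z^2$ weak mixing implies strong mixing on squares. Their hypothesis concerns all boundary conditions, and our main theorem derives it from a property of one measure. Section \ref{seccuts} also uses their observation that influence cannot travel far along a one-dimensional boundary layer.

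Gaussian concentration for one translation invariant Gibbs measure is known to exclude other translation invariant ones \cite{CR22}. That argument uses large deviations of volume order, which a Poincar\'e inequality does not directly provide. For a recent discussion of infinite volume functional inequalities, see \cite{A26}.

\subsubsection{Droplets and Other Tools}

Huse and Fisher \cite{HF87} predicted that large droplets prevent exponential relaxation in a pure phase in two dimensions. For the nearest neighbour Ising model this is known through test functions built from the phase separation picture; see \cite{M99,BM02}. Our order parameter replaces those test functions when nothing is known about the phases.

We borrow three further ideas. Lemma \ref{decorr} comes from the detectability lemma \cite{AALV09}, with the proof of \cite{AAV16}; see also \cite{GH16}. The tail recursion in Lemma \ref{tail} is that of Gromov and Milman \cite{GM83}. The use of Hamming neighbourhoods of rare sets follows the blowing-up arguments of ergodic theory (see \emph{e.g.} \cite{MS94}).

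\subsection{Overview of the Paper}

Section \ref{secpre} contains the definitions, the main results and some elementary coupling inequalities. In Section \ref{secrings} we define good rings and the order parameter. In Section \ref{secdrop} we rule out droplets. Section \ref{seccouple} turns this into total variation estimates, and Section \ref{seccuts} completes the proof of the main theorem. Applications are given in Section \ref{secapp}. The proofs of the standard lemmas are collected in the appendix.

\section{Preliminaries and Main Results}\label{secpre}

Let $S$ be a finite set with $q\ge2$ elements. We use the supremum norm $|\cdot|$ on $\Z^2$ and write $d$ for the corresponding distance between sets. An \emph{interaction of range $r$} is a family of functions $\Phi_U:S^U\to\mathbb R$, indexed by the finite sets $U\subset\Z^2$, such that $\Phi_U=0$ when $U$ has diameter greater than $r$, and $\|\Phi\|:=\sup_U\|\Phi_U\|_\infty<\infty$.

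For finite $\Lambda$ and $\eta\in S^{\Z^2}$, let $\gamma_\Lambda^\eta$ be the probability measure on configurations equal to $\eta$ off $\Lambda$ with weights proportional to
\[
\exp\Big(-\sum_{U\cap\Lambda\ne\emptyset}\Phi_U(\sigma)\Big).
\]
We write $\gamma_\Lambda f(\eta)=\gamma_\Lambda^\eta(f)$ and $\gamma_x=\gamma_{\{x\}}$. A probability measure $\nu$ on $S^{\Z^2}$ is \emph{Gibbs in $\Lambda$} if $\nu\gamma_\Lambda=\nu$. It is a \emph{Gibbs measure} if this holds for every finite $\Lambda$. We denote by $\cF_U$ the $\sigma$-algebra generated by the spins in $U$, and set
\[
\|\nu-\nu'\|_U=\sup_{E\in\cF_U}|\nu(E)-\nu'(E)|.
\]

\begin{defn}
A Gibbs measure $\mu$ has a \emph{spectral gap} $\lambda>0$ if every local function $f$ satisfies
\begin{equation}\label{poincare}
\lambda\Var_\mu(f)\le\cE_\mu(f):=\sum_{x\in\Z^2}\mu\big((f-\gamma_xf)^2\big).
\end{equation}
\end{defn}

\begin{defn}
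The interaction is \emph{weakly mixing} if there are $C,c>0$ such that, for all finite $U\subset\Lambda$ and all $\eta,\eta'$,
\begin{equation}\label{wm}
\|\gamma_\Lambda^\eta-\gamma_\Lambda^{\eta'}\|_U\le C\sum_{x\in U}e^{-c\,d(x,\Lambda^c)}.
\end{equation}
\end{defn}

Weak mixing implies that the Gibbs measure is unique. Our main result is:

\begin{thm}\label{main}
Let $\Phi$ be an interaction of range $r$ on $\Z^2$. If some Gibbs measure has a spectral gap $\lambda>0$, then $\Phi$ is weakly mixing. The constants in \eqref{wm} depend only on $q$, $r$, $\|\Phi\|$ and $\lambda$.
\end{thm}

We now turn to the dynamics. A \emph{stochastic Ising model} consists of a translation invariant finite range interaction with $S=\{-1,1\}$, together with strictly positive, translation invariant, finite range spin flip rates satisfying detailed balance \cite[Chapter IV]{L85}. Let $P_t$ be its semigroup. Its Dirichlet form in a Gibbs measure $\mu$ is within constant factors of $\cE_\mu$, so \eqref{poincare} for some $\lambda>0$ is equivalent to exponential convergence in $L^2(\mu)$.

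The model is \emph{uniformly exponentially ergodic} if there are a measure $\mu$ and $c>0$ such that $\|P_tf-\mu(f)\|_\infty\le C_fe^{-ct}$ for every local $f$ and all $t\ge0$. A measure $\mu$ satisfies the \emph{logarithmic Sobolev inequality} with constant $C$ if $\mu(f^2\log f^2)-\mu(f^2)\log\mu(f^2)\le C\cE_\mu(f)$ for all local $f$. In finite volume, the sum in $\cE_\mu$ runs over the sites of that volume.

We quote the following theorem, which is not used in the proof of Theorem \ref{main}.

\begin{thm}[\cite{MOS}, using \cite{MO2}]\label{mos}
Suppose that the interaction of a stochastic Ising model on $\Z^2$ is weakly mixing. Then the model is uniformly exponentially ergodic. Moreover, there are $\ell_0$ and $C$ such that the logarithmic Sobolev inequality holds with constant $C$ for the Gibbs measure, and for $\gamma_\Lambda^\eta$ for every $\eta$ and every square $\Lambda$ whose side is a multiple of $\ell_0$.
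\end{thm}

Together, the two theorems give:

\begin{thm}\label{equiv}
For a stochastic Ising model on $\Z^2$, the following are equivalent.
\begin{enumerate}
\item[(a)] Some Gibbs measure has a spectral gap.
\item[(b)] The interaction is weakly mixing.
\item[(c)] Some Gibbs measure satisfies a logarithmic Sobolev inequality.
\item[(d)] The model is uniformly exponentially ergodic.
\end{enumerate}
\end{thm}

Theorem \ref{main} is proved in Section \ref{seccuts}, and Theorem \ref{equiv} in Section \ref{secapp}.

\subsection{Reduction to Range One}

Partition $\Z^2$ into $r\times r$ blocks and regard each block as one spin. The new interaction has range one. If $x$ belongs to a block $V$, then $\mu((f-\gamma_xf)^2)\le\mu((f-\gamma_Vf)^2)$, so the new system has a gap $\lambda/r^2$.

Weak mixing for the block system implies \eqref{wm} for the original one. Indeed, $\gamma_\Lambda^\eta$ is a mixture of measures $\gamma^\xi_{\Lambda'}$, where $\Lambda'$ is the union of the blocks contained in $\Lambda$. If some point of $U$ is within distance $r$ of $\Lambda^c$, then \eqref{wm} is trivial for large $C$.

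Until the end of Section \ref{seccuts}, we therefore assume that $r=1$, and we fix a Gibbs measure $\mu$ satisfying \eqref{poincare}. We also fix $b$ such that $\gamma_x^\eta(\sigma_x=s)\ge e^{-b}$ for all $x,\eta,s$. Constants, thresholds and rates of convergence depend only on $q,b,\lambda$ and any parameters named explicitly. To ensure this, the suprema and infima defining $w$, $v$ and $p$ below are also taken over all systems with these values of $q,b,\lambda$.

\subsection{Notation and Elementary Couplings}

Sites $x,y$ are \emph{adjacent} if $|x-y|=1$, and $\partial\Lambda$ is the set of sites outside $\Lambda$ adjacent to $\Lambda$. The law of the spins in $\Lambda$ under $\gamma_\Lambda^\eta$ depends only on $\eta_{\partial\Lambda}$. Let
\[
Q_t(x)=\{y:|y-x|<t\}.
\]
For integer $t$, the \emph{ring} $\partial Q_t(x)$ has $8t$ sites. We omit the centre when it plays no role. Hamming distance between configurations is denoted by $d_H$.

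\begin{lemma}\label{energy}
Put $B=qe^{b+1}$, and let $U$ be finite.
\begin{enumerate}
\item[(i)] If $\nu$ is Gibbs in $U$, then $\nu(\sigma_U=\xi)\ge e^{-b|U|}$ for every $\xi\in S^U$.
\item[(ii)] If $\nu$ is Gibbs in $U$, then $\nu(E)\le e^{b|\partial U|}\mu(E)$ for every $E\in\cF_U$.
\item[(iii)] If $|U|\le n$, $0<k\le n$ and $Z\subset S^U$, then
\[
\mu\big(d_H(\sigma_U,Z)\le k\big)\le(Bn/k)^k\,\mu(\sigma_U\in Z).
\]
\end{enumerate}
\end{lemma}

We measure the influence of the boundary in two ways. For finite $U\subset\Lambda$, let
\[
D(U,\Lambda)=\sup_{\nu,\nu'}\|\nu-\nu'\|_U,\qquad
W(U,\Lambda)=\sup_{\nu,\nu'}\ \min\ \mathbb E\,d_H(\sigma_U,\sigma'_U).
\]
Here $\nu,\nu'$ range over measures that are Gibbs in $\Lambda$, and the minimum is over their couplings. By convexity it is enough to consider the measures $\gamma_\Lambda^\eta$. Both quantities are nonincreasing in $\Lambda$, and $W(U,\Lambda)\le|U|\,D(U,\Lambda)$.

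\begin{lemma}\label{seq}
Let $U_1,\dots,U_n$ be disjoint subsets of $\Lambda$ with union $U$. Suppose that
$U_i\subset\Lambda_i\subset\Lambda\setminus(U_1\cup\dots\cup U_{i-1})$ for each $i$. Then
\[
W(U,\Lambda)\le\sum_iW(U_i,\Lambda_i),\qquad 1-D(U,\Lambda)\ge\prod_i\big(1-D(U_i,\Lambda_i)\big).
\]
Also, if $U\subset\Lambda'$ and $\Lambda'\cup\partial\Lambda'\subset\Lambda$, then $D(U,\Lambda)\le D(U,\Lambda')\,D(\partial\Lambda',\Lambda)$.
\end{lemma}

Both lemmas are proved in Appendix \ref{appel}.

\section{Decorrelation and Good Rings}\label{secrings}

In this section we show that typical boundary conditions have little influence, and that they keep this property when a small fraction of their spins is changed. The starting point is the following consequence of \eqref{poincare}, proved in Appendix \ref{appdet}.

\begin{lemma}\label{decorr}
There are $C,c_0>0$ such that, for all finite $U\subset\Lambda$ and $E\in\cF_U$,
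\[
\int\big(\gamma_\Lambda^\eta(E)-\mu(E)\big)^2\,\mu(d\eta)\le Ce^{-2c_0d(U,\Lambda^c)}.
\]
\end{lemma}

Fix $a\in(0,1/4)$ and then $\varepsilon\in(0,1)$ such that
\begin{equation}\label{choice}
a(8\log q+c_0+4)<c_0,\qquad (8B/\varepsilon)^{2\varepsilon}\le e^{a}.
\end{equation}

\begin{defn}
Let $R$ and $t$ be integers with $R\le t<2R$. A configuration $\xi$ on $\partial Q_t(x)$ is \emph{$R$-good} if
\[
\|\gamma^\xi_{Q_t(x)}-\mu\|_{Q_{aR}(x)}\le e^{-aR},
\]
and \emph{$R$-bad} otherwise. Let $u_t=u_t(\sigma)$ be the Hamming distance from $\sigma_{\partial Q_t(x)}$ to the set of $R$-bad configurations, with $u_t=\infty$ if there are none. Let $G_R(x)$ be the event that at least one of these $R$ rings carries an $R$-good configuration.
\end{defn}

\begin{lemma}\label{good}
The following hold for all large $R$ and all $x$.
\begin{enumerate}
\item[(i)] $\mu(u_t=0)\le e^{-3aR}$ for each $t$, and $\mu(\min_tu_t\le2\varepsilon R)\le e^{-aR}$.
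\item[(ii)] If $\nu$ is Gibbs in $Q_{2R}(x)$ and $E\in\cF_{Q_{aR}(x)}$, then
\[
\big|\nu(E\cap G_R(x))-\mu(E)\,\nu(G_R(x))\big|\le e^{-aR}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $h=\lceil aR\rceil$, so that $Q_{aR}=Q_h$. Both $\gamma^\xi_{Q_t}$ and $\mu$ are Gibbs in $Q_h$. Their distance on $Q_h$ is therefore at most their distance on $\partial Q_h$. Apply Lemma \ref{decorr} to each of the $q^{8h}$ configurations on $\partial Q_h$. By \eqref{choice}, for large $R$,
\[
\int\|\gamma^\xi_{Q_t}-\mu\|_{Q_h}\,\mu(d\xi)\le Cq^{8h}e^{-c_0(R-h)}\le e^{-4aR}.
\]
Markov's inequality gives $\mu(u_t=0)\le e^{-3aR}$. Lemma \ref{energy}(iii), with $n=16R$ and $k=2\varepsilon R$, gives $\mu(u_t\le2\varepsilon R)\le e^{-2aR}$. A union bound over $t$ completes (i).

For (ii), partition $G_R(x)$ according to the largest $t$ for which the ring is good. The event that this radius equals $t$ depends only on spins outside $Q_t(x)$. Given those spins, the conditional probability of $E$ is within $e^{-aR}$ of $\mu(E)$.
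\end{proof}

We can now define the order parameter. Let $\varphi$ be equal to $1$ on $[0,1]$, equal to $0$ on $[1+\varepsilon R,\infty]$, and linear in between. Put
\[
V_R(x)=\frac1R\sum_{t=R}^{2R-1}\varphi(u_t)\in[0,1].
\]
Let $A_R(x)$ be the indicator of the event that $V_R(x)$ can be changed by changing a single spin. Both variables depend only on the spins in $Q_{2R}(x)$.

\begin{lemma}\label{order}
For large $R$, changing one spin changes $V_R(x)$ by at most $(\varepsilon R^2)^{-1}$. Moreover,
\[
\one_{G_R(x)^c}\le V_R(x),\qquad A_R(x)\le\one_{G_R(x)},\qquad \mu(V_R(x))\le e^{-aR},\qquad \mu(A_R(x))\le e^{-aR}.
\]
\end{lemma}

\begin{proof}
A site lies on at most one of the rings, and changing its spin moves the corresponding $u_t$ by at most one. This gives the Lipschitz bound. Off $G_R(x)$ every $u_t$ is zero, so $V_R(x)=1$.

If $A_R(x)=1$, then $1\le u_t<\varepsilon R+2$ for some $t$. If $V_R(x)>0$, then $u_t<\varepsilon R+1$ for some $t$. The remaining claims follow from these two facts and Lemma \ref{good}(i).
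\end{proof}

\section{Ruling Out Droplets}\label{secdrop}

The goal of this section is to show that, under any boundary condition, the system looks like $\mu$ near most sites of a large box.

Fix an integer $K$. We call integers $R_1<\dots<R_K$ \emph{admissible} if $R_1$ is large enough for Lemmas \ref{good} and \ref{order}, and
\[
K^2e^{-aR_1}\le1,\qquad R_{k+1}\ge 8R_k/a\quad(1\le k<K).
\]
We abbreviate $V_{R_k},A_{R_k},G_{R_k}$ to $V_k,A_k,G_k$. For a box $Q_L$ with any centre, define
\[
N=\frac1K\sum_{k=1}^K\sum_{x\in Q_L}V_k(x),\qquad M=\sum_{k=1}^K\sum_{x\in Q_L}A_k(x).
\]
The trivial bound on $M$ is $4KL^2$. The next lemma removes the factor $K$ outside an event whose probability is exponentially small in the volume.

\begin{lemma}\label{sparse}
For admissible scales, there is $\kappa=\kappa(K,R_K)>0$ such that $\mu(M>48L^2)\le e^{-\kappa L^2}$ for all $L$ large enough in terms of $K$ and $R_K$.
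\end{lemma}

\begin{proof}
Let $Y_k(z)$ be the average of $A_k(x)$ over $\{x:|x-z|\le aR_k/4\}$, and put $Y(z)=\sum_kY_k(z)$. This variable takes values in $[0,K]$ and depends only on the spins in $Q_{3R_K}(z)$. We claim that
\begin{equation}\label{meanY}
\nu(Y(z))\le2\quad\text{for every $\nu$ that is Gibbs in }Q_{3R_K}(z).
\end{equation}

Let $j<k$, $|x-z|\le aR_k/4$ and $|y-z|\le aR_j/4$. Admissibility gives $Q_{2R_j}(y)\subset Q_{aR_k}(x)$. By Lemmas \ref{good}(ii) and \ref{order},
\[
\nu\big(A_k(x)A_j(y)\big)\le\nu\big(\one_{G_k(x)}A_j(y)\big)\le\mu(A_j(y))+e^{-aR_k}\le2e^{-aR_1}.
\]
Hence $\nu(Y_k(z)Y_j(z))\le2e^{-aR_1}$. Since $Y_k^2\le Y_k$, we obtain
\[
\nu(Y(z))^2\le\nu(Y(z)^2)\le\nu(Y(z))+2K^2e^{-aR_1}\le\nu(Y(z))+2,
\]
which proves \eqref{meanY}.

Split the points $z\in Q_{2L}$ into residue classes modulo $6R_K$ in each coordinate. Within one class, the boxes $Q_{3R_K}(z)$ are disjoint and nonadjacent. Given the spins outside these boxes, the variables $Y(z)$ are independent under $\mu$, and by \eqref{meanY} their means are at most $2$. By Hoeffding's inequality, their average over a class of size $n$ exceeds $3$ with probability at most $e^{-2n/K^2}$.

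There are $36R_K^2$ classes, each of size at least a constant times $L^2/R_K^2$. Thus, outside an event of probability $e^{-\kappa L^2}$,
\[
M\le\sum_{z\in Q_{2L}}Y(z)\le3|Q_{2L}|\le48L^2.\qedhere
\]
\end{proof}

\begin{lemma}\label{tail}
There is $c_1>0$, independent of $K$ and of the scales, with the following property. If the scales are admissible and $\delta\ge8e^{-aR_1}$, then for all $L$ large enough in terms of $K$ and $R_K$,
\[
\mu(N>2\delta L^2)\le2e^{-c_1\delta\sqrt K\,L}+2Ke^{-\kappa L^2}.
\]
\end{lemma}

\begin{proof}
Let $\nabla_yN(\sigma)$ be the largest absolute change in $N$ that can result from changing the spin at $y$. By Lemma \ref{order},
\[
\nabla_yN\le\frac1K\sum_k\frac1{\varepsilon R_k^2}\sum_{x\in Q_L:\,|x-y|<2R_k}A_k(x).
\]
Since $|Q_{2R_k}|\le16R_k^2$, this gives $\nabla_yN\le16/\varepsilon$ and $\sum_y\nabla_yN\le16M/(\varepsilon K)$. Therefore
\[
\Gamma:=\sum_y(\nabla_yN)^2\le\frac{256M}{\varepsilon^2K}.
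\]
Put $C_1=256\cdot48/\varepsilon^2$. We always have $\Gamma\le C_1L^2$, and by Lemma \ref{sparse} we have $\Gamma\le C_1L^2/K$ outside an event of probability $e^{-\kappa L^2}$.

Write $T(s)=\mu(N>s)$. As $\mu(N)\le4L^2e^{-aR_1}\le\delta L^2/2$, we have $T(s)\le1/2$ for $s\ge\delta L^2$. Fix such an $s$, and let
\[
h=2L\sqrt{C_1/(\lambda K)},\qquad f=\min\{(N-s)_+,h\}.
\]
Then $\Var_\mu(f)\ge\mu(f=0)\,\mu(f=h)\,h^2\ge h^2T(s+h)/2$.

Let $\sigma\sim\mu$, and obtain $\sigma'$ by resampling the spin at $y$. The pair is exchangeable, so
\[
\mu\big((f-\gamma_yf)^2\big)=\mathbb E\big(f(\sigma)-f(\sigma')\big)_+^2\le\mu\big((\nabla_yN)^2\one_{N>s}\big).
\]
Summing over $y$ gives $\cE_\mu(f)\le(C_1L^2/K)\,T(s)+C_1L^2e^{-\kappa L^2}$. By \eqref{poincare},
\[
T(s+h)\le\tfrac12T(s)+Ke^{-\kappa L^2}.
\]
Iterating this $\lfloor\delta L^2/h\rfloor$ times, starting from $s=\delta L^2$, proves the lemma.
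\end{proof}

We now compare this bound with the cost of imposing a boundary condition.

\begin{prop}\label{local}
For every $\ell\ge1$,
\[
\lim_{L\to\infty}\ \sup_{z,\nu}\ \frac1{L^2}\sum_{x\in Q_L(z)}\|\nu-\mu\|_{Q_\ell(x)}=0,
\]
where $\nu$ ranges over the measures that are Gibbs in $Q_L(z)$.
\end{prop}

\begin{proof}
Fix $\delta>0$. First choose $K$ with $c_1\delta\sqrt K>16b$. Then choose admissible scales with $aR_1\ge\ell$ and $8e^{-aR_1}\le\delta$.

Let $L\ge2R_K$, and let $\nu$ be Gibbs in $Q_{L+2R_K}$. This box determines $N$, and its boundary has at most $16L$ sites. Lemmas \ref{energy}(ii) and \ref{tail} give
\[
\nu(N>2\delta L^2)\le e^{16bL}\big(2e^{-c_1\delta\sqrt KL}+2Ke^{-\kappa L^2}\big),
\]
which tends to zero as $L\to\infty$. Since $N\le4L^2$, we have $\nu(N)\le3\delta L^2$ for large $L$.

For $x\in Q_L$ and each $k$, Lemmas \ref{good}(ii) and \ref{order} give
\[
\|\nu-\mu\|_{Q_\ell(x)}\le e^{-aR_k}+\nu(G_k(x)^c)\le e^{-aR_1}+\nu(V_k(x)).
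\]
Averaging over $k$ and summing over $x\in Q_L$, we obtain a total of at most $4\delta L^2$. The set $Q_{L+2R_K}\setminus Q_L$ has only $O(R_KL)$ sites, and $\delta$ was arbitrary.
\end{proof}

\section{From Local Agreement to Total Variation}\label{seccouple}

In this section we couple arbitrary boundary conditions so that they agree on all of a rectangle except a thin layer along its boundary.

\subsection{Agreement in Hamming Distance}

A good ring controls only a fixed fraction of the box inside it. The next proof handles the rest of the box by repeating the coupling at smaller scales.

\begin{prop}\label{hamming}
We have $\displaystyle w:=\limsup_{t\to\infty}\ \sup_z\ \frac{W(Q_t(z),Q_t(z))}{|Q_t|}=0$.
\end{prop}

\begin{proof}
Fix $\delta>0$, and choose $\ell$ such that $W(Q_\ell,Q_\ell)\le(w+\delta)|Q_\ell|$ for every centre.

Let $R$ be large in terms of $\ell$ and $\delta$, and let $F=Q_R(x)\setminus Q_{aR}(x)$. Then $|F|\le(1-a^2/2)|Q_R|$. All but $O(\ell R)$ sites of $F$ can be covered by disjoint translates of $Q_\ell$ contained in $F$. Lemma \ref{seq} therefore gives $W(F,F)\le(w+\delta)|F|+O(\ell R)$.

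Suppose that two configurations on $\partial Q_R(x)$ are both $R$-good. We can couple the resulting measures to agree on $Q_{aR}(x)$ with probability at least $1-2e^{-aR}$, and then couple them on $F$. The expected number of disagreements in $Q_R(x)$ is at most
\begin{equation}\label{cell}
\big((1-a^2/2)w+2\delta\big)|Q_R|.
\end{equation}

Now let $\nu,\nu'$ be Gibbs in a much larger box $Q_L$. Given $x_0$, call $Q_R(x)$ a \emph{cell} if $x\in x_0+2R\Z^2$ and $Q_{R+1}(x)\subset Q_L$. The cells are pairwise nonadjacent, and they cover all but $O(L^2/R+RL)$ sites of $Q_L$.

By Lemma \ref{good}(i), the boundary of the cell at $x$ is $R$-bad under $\nu$ with probability at most $e^{-3aR}+\|\nu-\mu\|_{Q_{R+1}(x)}$, and similarly for $\nu'$. Average over the $4R^2$ choices of $x_0$ and apply Proposition \ref{local}. For some $x_0$, the expected number of cells with a bad boundary, summed over the two measures, is at most
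\[
\frac{8e^{-3aR}L^2+o(L^2)}{4R^2}\qquad(L\to\infty).
\]

Sample the spins outside the cells independently under $\nu$ and $\nu'$. The cells are then conditionally independent. Use \eqref{cell} in each cell for which both boundaries are good, and any coupling in the others. Letting $L\to\infty$ gives
\[
w\le(1-a^2/2)w+2\delta+2e^{-3aR}+O(1/R).
\]
Let $R\to\infty$ and then $\delta\to0$.
\end{proof}

\subsection{Agreement Away from the Boundary}

The following lemma converts approximate agreement on a contour into exact agreement inside it.

\begin{lemma}\label{convert}
Let $U\subset Q$ be finite sets, let $m=d(U,Q^c)$, and suppose that $|\partial Q|\le n$ and $0<k\le n$. Let $\nu$ be Gibbs in $Q$. If $\nu$ and $\mu$ can be coupled with at most $u$ expected disagreements on $\partial Q$, then
\[
\|\nu-\mu\|_U\le\frac uk+C(Bn/k)^ke^{-c_0m/2}.
\]
\end{lemma}

\begin{proof}
Fix $E\in\cF_U$. Let $Z$ be the set of configurations $\xi$ on $\partial Q$ with $|\gamma_Q^\xi(E)-\mu(E)|>e^{-c_0m/2}$. Lemma \ref{decorr} gives $\mu(\sigma_{\partial Q}\in Z)\le Ce^{-c_0m}$. By the coupling and Markov's inequality,
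\[
\nu(\sigma_{\partial Q}\in Z)\le u/k+\mu\big(d_H(\sigma_{\partial Q},Z)\le k\big).
\]
Bound the last term by Lemma \ref{energy}(iii), and use $|\nu(E)-\mu(E)|\le e^{-c_0m/2}+\nu(\sigma_{\partial Q}\in Z)$.
\end{proof}

\begin{cor}\label{margin}
For each $\delta\in(0,1)$, we have $D(Q_{(1-\delta)t}(z),Q_t(z))\to0$ as $t\to\infty$, uniformly in $z$.
\end{cor}

\begin{proof}
Let $\nu$ be Gibbs in $Q_t$. By Proposition \ref{hamming}, we can couple $\nu$ and $\mu$ with $o(t^2)$ expected disagreements in $Q_t$. One of the rings $\partial Q_s$ with $(1-\delta/2)t\le s<t$ carries $o(t)$ of them. Apply Lemma \ref{convert} with $Q=Q_s$, $m\ge\delta t/2$, $n=8t$ and $k=\beta t$, where $\beta\in(0,1)$ satisfies $(8B/\beta)^\beta<e^{c_0\delta/4}$.
\end{proof}

\subsection{Segments and Rectangles}

We next shrink the margin in Corollary \ref{margin} from $\delta t$ to a small power of $t$. A \emph{segment} is a horizontal or vertical set $I$ of consecutive sites; we regard its direction as given. Its \emph{slab} $I^m$ is the rectangle obtained by moving the sites of $I$ up to $m$ steps in the perpendicular direction. For a rectangle $\Lambda$, let
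\[
\Lambda[m]=\{x\in\Lambda:d(x,\Lambda^c)>m\}.
\]

\begin{lemma}\label{cantor}
There is $C$ such that $W(I,I^m)\le Cm^{1/10}$ for every segment $I$ with $|I|\le m$.
\end{lemma}

\begin{proof}
Let $v(\ell)$ be the supremum of $W(I,I^{\lfloor|I|/2\rfloor})$ over segments with $|I|\le\ell$. It is enough to show that $v(\ell)\le C\ell^{1/10}$. Put $\delta=3^{-11}$.

Let $|I|=\ell$ be large and $t=\lfloor(\ell+1)/2\rfloor$. The slab $I^{\lfloor\ell/2\rfloor}$ contains a box $Q_t(z)$ whose midline is $I$, with at most one endpoint removed. Let $s=\lfloor(1-\delta)t\rfloor-1$. By Corollary \ref{margin}, two measures that are Gibbs in the slab can be coupled to agree on the ring $\partial Q_s(z)$ with probability at least $1-\delta$.

Reveal only this ring. If the two configurations agree on it, make them agree in $Q_s(z)$. If not, couple them on the midline of $Q_s(z)$ with at most $v(\ell)$ expected disagreements. The rest of $I$ consists of two sites on the ring and two end segments of length at most $\delta\ell$. The slabs of the end segments avoid the ring, its interior and each other. These segments therefore contribute at most $2v(\delta\ell)$.

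Since $v$ is nondecreasing, there is $\ell_0$ such that, for all $\ell$,
\[
v(\ell)\le\max\{\ell_0,\ \delta v(\ell)+2v(\delta\ell)+2\}.
\]
As $v(\ell)$ is finite, $v(\ell)\le\max\{\ell_0,3v(\delta\ell)+3\}$. Iteration gives $v(\ell)=O(\ell^{1/11})$.
\end{proof}

\begin{prop}\label{rect}
For all large integers $m$, every rectangle $\Lambda$ with sides at most $m^{5/2}$ satisfies $D(\Lambda[m],\Lambda)\le m^{-10}$.
\end{prop}

\begin{proof}
For $1\le\alpha\le5/2$, consider the following two statements.
\begin{itemize}
\item $\mathrm{Seg}(\alpha)$: there is $C$ such that $W(I,I^m)\le Cm^{1/10}$ whenever $|I|\le m^\alpha$.
\item $\mathrm{Rec}(\alpha)$: for large $m$, $D(\Lambda[m],\Lambda)\le m^{-10}$ whenever $\Lambda$ has sides at most $m^\alpha$.
\end{itemize}
Lemma \ref{cantor} is $\mathrm{Seg}(1)$. We show that $\mathrm{Seg}(\alpha)$ implies $\mathrm{Rec}(\alpha+1/2)$ for $\alpha\le2$, and that $\mathrm{Rec}(\alpha)$ implies $\mathrm{Seg}(\alpha)$ for $\alpha>1$. Alternating these implications gives $\mathrm{Rec}(5/2)$.

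\medskip
Assume $\mathrm{Seg}(\alpha)$. Let $\Lambda$ have sides at most $m^{\alpha+1/2}$, and put $j=\lfloor m/\log^2m\rfloor$ and $i=\lfloor j/3\rfloor$. We first show that, for large $m$,
\begin{equation}\label{half}
D(\Lambda[j],\Lambda)\le1/2.
\end{equation}
We may assume that $\Lambda[j]$ is nonempty. Then $Q=\Lambda[2i]$ has sides longer than $2i$, and $d(\Lambda[j],Q^c)>i$.

Divide $\partial Q$ into $O(m^{1/2}\log^{2\alpha}m)$ segments of length at most $i^\alpha$. List first the segments of the two horizontal sides, including the corners, and then those of the vertical sides. For each segment $I$, the slab $I^i$ lies in $\Lambda$ and avoids all earlier segments. By Lemma \ref{seq} and $\mathrm{Seg}(\alpha)$, we have $W(\partial Q,\Lambda)\le m^{2/3}$ for large $m$.

Apply Lemma \ref{convert} with $k=m^{3/4}$ and $n=4m^{\alpha+1/2}$. Every $\nu$ that is Gibbs in $\Lambda$ satisfies
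\[
\|\nu-\mu\|_{\Lambda[j]}\le m^{-1/12}+C\exp\big(Cm^{3/4}\log m-c_0i/2\big).
\]
The right side tends to zero, which proves \eqref{half}.

Now let $\Lambda_k=\Lambda[k(j+1)]$. Each nonempty $\Lambda_k$ is a rectangle to which \eqref{half} applies, and $\partial\Lambda_{k+1}\subset\Lambda_k[j]$. The last part of Lemma \ref{seq} gives, for large $m$,
\[
D(\Lambda[m],\Lambda)\le2^{-\lfloor m/(j+1)\rfloor}\le m^{-10}.
\]

\medskip
Next assume $\mathrm{Rec}(\alpha)$ with $\alpha>1$. Let $m$ be large and $|I|\le m^\alpha$. The sides of $I^m$ are at most $m^\alpha$. Divide $I$ into the possibly empty central part $I\cap I^m[m]$ and two end segments of length at most $m$. Couple the central part first. By Lemmas \ref{seq} and \ref{cantor},
\[
W(I,I^m)\le m^{\alpha-10}+2Cm^{1/10}.
\]
Small values of $m$ are absorbed into the constant, so $\mathrm{Seg}(\alpha)$ holds.
\end{proof}

\section{Cutting the Boundary Layer}\label{seccuts}

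By Proposition \ref{rect}, a change in the boundary condition affects only a thin layer. In this section we show that the effect of changing one spin does not travel far along this layer. We begin by estimating the probability that two configurations can be made to agree on a whole segment.

\begin{lemma}\label{cut}
Let $p(\ell)=\inf\{1-D(I,I^\ell):|I|\le\ell\}$. Then $p(\ell)\ge\ell^{-1/4}$ for all large $\ell$.
\end{lemma}

\begin{proof}
Lemma \ref{energy}(i) gives $p(\ell)\ge e^{-b\ell}>0$.

Let $\ell$ be large, let $|I|\le\ell$, and put $m=\lceil(2\ell+1)^{2/5}\rceil$, so that $m\le\ell^{0.45}$. Divide $I$ into the central part $I\cap I^\ell[m]$ and two end segments of length at most $m$. By Proposition \ref{rect}, the central part can be made to agree with probability at least $1/2$. Apply Lemma \ref{seq}, using slabs of half-width $m$ for the ends. This gives $p(\ell)\ge p(m)^2/2$.

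The function $g(\ell)=\log(2/p(\ell))$ thus satisfies $g(\ell)\le2g(m)$, and so
\[
\frac{g(\ell)}{\log\ell}\le0.9\,\frac{g(m)}{\log m}.
\]
By induction this ratio is bounded. Since $m\to\infty$ with $\ell$, its upper limit is zero.
\end{proof}

Let $\alpha(L)$ be the supremum of the least expected number of disagreements in $\Lambda$ under a coupling of $\gamma_\Lambda^\eta$ and $\gamma_\Lambda^{\eta'}$. The supremum is over all squares $\Lambda$ of side $L$, and all $\eta,\eta'$ that differ at a single site of $\partial\Lambda$.

\begin{prop}\label{single}
We have $\alpha(L)=O(L^{9/10})$.
\end{prop}

\begin{proof}
Let $\eta,\eta'$ differ only at $y\in\partial\Lambda$. Let $L$ be large and $m=\lceil L^{2/5}\rceil$. By Proposition \ref{rect}, we can couple the spins in $\Lambda[m]$ to agree with probability at least $1-L^{-4}$. Failure contributes at most $L^{-2}$ to the expectation. On success, it remains to couple the frame $F=\Lambda\setminus\Lambda[m]$, whose two boundary conditions differ only at $y$.

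A \emph{cut} is a segment of $m$ sites in $F$, perpendicular to a side of $\Lambda$, that joins that side to the corresponding side of $\Lambda[m]$. Along each side of $\Lambda[m]$, place as many cuts as fit at spacing $m+1$. Discard any cut that contains a site adjacent to $y$. For each remaining cut $I$, the slab $I^m$ lies in $F$ and meets no other cut. The cuts divide $F$ into arcs of $O(m^2)$ sites each, and only one arc is adjacent to $y$.

Put $n=\lfloor L/(2m)\rfloor$. Make one list of the first $n$ cuts clockwise from this arc, and another of the first $n$ cuts counterclockwise. For large $L$ the lists are disjoint. Go through each list in order, revealing one cut at a time under a maximal coupling, and stop at the first cut on which the configurations agree.

Whatever has been revealed so far, both conditional measures are Gibbs in the slab of the next cut. By Lemma \ref{cut}, each attempt succeeds with conditional probability at least $m^{-1/4}$. The probability that one of the lists contains no success is therefore at most $2\exp(-nm^{-1/4})\le e^{-c\sqrt L}$. This event contributes $o(1)$ to the expectation.

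Otherwise, let $T$ and $T'$ be the numbers of attempts made in the two lists. The two successful cuts separate $F$ into a near part and a far part. The near part contains all the failed cuts and all the neighbours of $y$ in $F$. The far part thus has the same boundary condition in both copies, and we couple it identically. The near part has $O(m^2(T+T'))$ sites, and $T,T'$ are dominated by geometric variables of mean $m^{1/4}$. The expected number of disagreements is $O(m^{9/4})=O(L^{9/10})$.
\end{proof}

The following is a form of the criterion of Dobrushin and Shlosman \cite{DS85}. A proof is included in Appendix \ref{appds}.

\begin{lemma}\label{ds}
If an interaction of range one satisfies $\alpha(L)\le L/50$ for some $L$, then \eqref{wm} holds with constants depending only on $L$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{main}]
After the reduction to range one, Proposition \ref{single} gives $\alpha(L)<L/50$ for some $L$ depending only on $q,b,\lambda$. Apply Lemma \ref{ds}.
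\end{proof}

\section{Applications and Extensions}\label{secapp}

In this section we prove Theorem \ref{equiv} and record three consequences of the main results.

\subsection{Equivalence of the Two Modes of Convergence}

\begin{proof}[Proof of Theorem \ref{equiv}]
Theorem \ref{main} shows that (a) implies (b). Theorem \ref{mos} shows that (b) implies (c) and (d). Applying the logarithmic Sobolev inequality to $1+\delta f$ and letting $\delta\to0$ shows that (c) implies (a).

Finally, assume (d). Gibbs measures are reversible for the dynamics, so the limiting measure $\mu$ is the unique Gibbs measure. For local $f$ with $\mu(f)=0$, we have $\mu(fP_tf)\le C'_fe^{-ct}$. The spectral measure of $f$ for the negative of the generator is therefore supported in $[c,\infty)$. Since the Dirichlet form is comparable to $\cE_\mu$, this gives (a).
\end{proof}

\subsection{Phase Coexistence}

The contrapositive of Theorem \ref{main} confirms the qualitative part of the droplet prediction of \cite{HF87} for all planar models in our class.

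\begin{cor}
If a bounded finite range interaction on $\Z^2$ with finitely many spin values has more than one Gibbs measure, then none of its Gibbs measures has a spectral gap.
\end{cor}

No symmetry between the phases is required, and the couplings may be inhomogeneous and of either sign. For example, the corollary applies to the disordered phase of the planar Potts model with $q>4$ at the transition point. That phase has exponentially decaying correlations, but it coexists with the ordered phases \cite{DGHMT}.

\subsection{One Boundary Condition Controls All Others}

\begin{cor}
Consider a stochastic Ising model on $\Z^2$. Suppose that, along some sequence of squares increasing to $\Z^2$, with some choice of fixed, free or periodic boundary conditions, the finite volume spectral gaps are bounded away from zero. Then all the conclusions of Theorem \ref{mos} hold. In particular, the logarithmic Sobolev constant is bounded uniformly over all fixed boundary conditions on the squares described there.
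\end{cor}

\begin{proof}
Any subsequential limit $\mu$ of the finite volume measures is a Gibbs measure. For a fixed local $f$ and a large enough square, both sides of the finite volume Poincar\'e inequality are determined by expectations of finitely many fixed local functions. The inequality therefore passes to $\mu$. Apply Theorems \ref{main} and \ref{mos}.
\end{proof}

\subsection{Perturbations of the Interaction}

\begin{cor}
Among translation invariant interactions of range $r$ on $\Z^2$ with $S=\{-1,1\}$, those having a Gibbs measure with a spectral gap form an open set.
\end{cor}

\begin{proof}
If there is a gap, then the block system satisfies $\alpha(L)<L/50$ for some $L$, by Proposition \ref{single}. For fixed $L$, the quantity $\alpha(L)$ is a maximum of finitely many continuous functions of $\Phi$. The inequality therefore persists under small perturbations. Lemma \ref{ds} and Theorem \ref{equiv} give a gap for the perturbed interaction.
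\end{proof}

\subsection{Limitations}

We prove nothing in dimensions $d\ge3$. There the exponent in Lemma \ref{tail} would be of order $\sqrt K\,L^{d/2}$, whereas imposing a boundary condition costs order $L^{d-1}$. The heuristics of \cite{HF87} suggest that pure phases do have a gap in high dimensions, in which case Theorem \ref{main} would fail there. We have also used bounded interactions throughout, so models with hard constraints are not covered.

\appendix

\section{Some Elementary Bounds}

\subsection{Finite Energy and Sequential Couplings}\label{appel}

\begin{proof}[Proof of Lemma \ref{energy}]
If $\nu$ is Gibbs in $U$ and $x\in U$, then conditioning on all spins other than $\sigma_x$ gives
\begin{equation}\label{fe}
\nu(\sigma_U=\xi)\ge e^{-b}\,\nu\big(\sigma_{U\setminus\{x\}}=\xi_{U\setminus\{x\}}\big).
\end{equation}
Iterating proves (i). For (ii), note that $\mu(E)\ge\mu(\sigma_{\partial U}=\xi)\,\gamma_U^\xi(E)\ge e^{-b|\partial U|}\gamma_U^\xi(E)$ for each $\xi$, and average over $\xi$.

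By \eqref{fe}, changing one spin of $\xi$ multiplies $\mu(\sigma_U=\xi)$ by at most $e^b$. The number of configurations within distance $k$ of a given one is at most $q^k\sum_{j\le k}\binom nj\le(eqn/k)^k$. These two bounds give (iii).
\end{proof}

\begin{proof}[Proof of Lemma \ref{seq}]
A measure that is Gibbs in $\Lambda$, conditioned on the spins in $U_1\cup\dots\cup U_{i-1}$, is Gibbs in $\Lambda_i$. We may thus couple the spins in $U_1,U_2,\dots$ successively, using at each step an optimal coupling of the two conditional laws. This proves the first two inequalities.

For the last one, couple maximally on $\partial\Lambda'$. If the configurations agree there, couple them identically in $\Lambda'$. Otherwise couple them maximally on $U$.
\end{proof}

\subsection{Decorrelation}\label{appdet}

\begin{proof}[Proof of Lemma \ref{decorr}]
All norms are in $L^2(\mu)$. Each $\gamma_x$ is an orthogonal projection, and $\gamma_x$ commutes with $\gamma_y$ unless $x$ and $y$ are adjacent.

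Let $f$ have mean zero and depend only on the spins in a finite set $U$. Let $U'$ be the set of sites within distance $4$ of $U$. Enumerate $U'$ as $x_1,\dots,x_n$, listing the four parity classes of $\Z^2$ one after another. Put $f_0=f$ and $f_j=\gamma_{x_j}f_{j-1}$. Sites in one class are not adjacent, so each class enlarges the set of relevant spins by distance at most one. Hence $f_n$ depends only on the spins in $U'$.

Consider $\|(1-\gamma_{x_i})f_j\|$ as $j$ increases from $i$ to $n$. It starts at zero. It does not increase at step $j$ unless $x_j$ is adjacent to $x_i$, in which case it increases by at most $\|f_j-f_{j-1}\|$. Every site has eight neighbours, so the Cauchy--Schwarz inequality gives
\[
\cE_\mu(f_n)\le64\sum_j\|f_j-f_{j-1}\|^2=64\big(\|f\|^2-\|f_n\|^2\big).
\]
By \eqref{poincare}, $\|f_n\|\le\theta\|f\|$, where $\theta^2=64/(64+\lambda)$.

Start with $f=\one_E-\mu(E)$ and repeat this construction $k=\lceil d(U,\Lambda^c)/4\rceil-1$ times. Every site used lies in $\Lambda$, and $\gamma_\Lambda\gamma_x=\gamma_\Lambda$ for $x\in\Lambda$. Therefore $\|\gamma_\Lambda f\|\le\theta^k$, which proves the lemma.
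\end{proof}

\subsection{The Finite Volume Criterion}\label{appds}

\begin{proof}[Proof of Lemma \ref{ds}]
Fix $U\subset\Lambda$ and $\eta,\eta'$. Put $\omega(x)=e^{-d(x,U)/L}$. Choose a coupling of $\gamma_\Lambda^\eta$ and $\gamma_\Lambda^{\eta'}$ that minimizes $\sum_{x\in\Lambda}\omega(x)\rho(x)$, where $\rho(x)=\mathbb P(\sigma_x\ne\sigma'_x)$.

Let $V\subset\Lambda$ be a square of side $L$. By the triangle inequality for the transport distance, the two configurations can be resampled in $V$ with at most $\alpha(L)\,d_H(\sigma_{\partial V},\sigma'_{\partial V})$ expected disagreements there. This produces another coupling. We have $\omega(x)\le e\,\omega(y)$ for $x\in V$ and $y\in\partial V$, so minimality gives
\[
\sum_{x\in V}\omega(x)\rho(x)\le e\,\alpha(L)\sum_{y\in\partial V}\omega(y)\rho(y).
\]

Let $\Lambda^\circ=\{x:d(x,\Lambda^c)\ge L\}$ and $J=(\Lambda\cup\partial\Lambda)\setminus\Lambda^\circ$. Sum the last inequality over $V$. Each $x\in\Lambda^\circ$ belongs to $L^2$ of the squares, and each $y$ belongs to the boundary of at most $4L+4$ of them. Since $e\,\alpha(L)(4L+4)\le L^2/2$, we obtain
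\[
\sum_{x\in\Lambda^\circ}\omega(x)\rho(x)\le\sum_{y\in J}\omega(y)\le\sum_{x\in U}\ \sum_{y:\,|y-x|>d(x,\Lambda^c)-L}e^{-|y-x|/L}\le C_L\sum_{x\in U}e^{-d(x,\Lambda^c)/(2L)}.
\]
If $U\subset\Lambda^\circ$, the left side is at least $\sum_{x\in U}\rho(x)\ge\|\gamma_\Lambda^\eta-\gamma_\Lambda^{\eta'}\|_U$. Otherwise \eqref{wm} holds trivially after increasing $C_L$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AALV09} D. Aharonov, I. Arad, Z. Landau and U. Vazirani (2009). The detectability lemma and quantum gap amplification. In \emph{Proc. 41st ACM Symposium on Theory of Computing}, 417--426.

\bibitem{AH87} M. Aizenman and R. Holley (1987). Rapid convergence to equilibrium of stochastic Ising models in the Dobrushin Shlosman regime. In \emph{Percolation Theory and Ergodic Theory of Infinite Particle Systems}, IMA Vol. Math. Appl. 8, 1--11. Springer.

\bibitem{AAV16} A. Anshu, I. Arad and T. Vidick (2016). Simple proof of the detectability lemma and spectral gap amplification. \emph{Phys. Rev. B} 93, 205142.

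\bibitem{A26} T. Austin (2026). Bernoullicity of unique equilibrium measures and differentiability of the pressure. arXiv:2611.37709.

\bibitem{BM02} T. Bodineau and F. Martinelli (2002). Some new results on the kinetic Ising model in a pure phase. \emph{J. Stat. Phys.} 109, 207--235.

\bibitem{CR22} J.-R. Chazottes and F. Redig (2022). Relative entropy, Gaussian concentration and uniqueness of equilibrium states. \emph{Entropy} 24, 1513.

\bibitem{DS85} R. L. Dobrushin and S. B. Shlosman (1985). Constructive criterion for the uniqueness of Gibbs field. In \emph{Statistical Physics and Dynamical Systems}, 347--370. Birkh\"auser.

\bibitem{DGHMT} H. Duminil-Copin, M. Gagnebin, M. Harel, I. Manolescu and V. Tassion (2021). Discontinuity of the phase transition for the planar random-cluster and Potts models with $q>4$. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 54, 1363--1413.

\bibitem{GH16} D. Gosset and Y. Huang (2016). Correlation length versus gap in frustration-free systems. \emph{Phys. Rev. Lett.} 116, 097202.

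\bibitem{GM83} M. Gromov and V. D. Milman (1983). A topological application of the isoperimetric inequality. \emph{Amer. J. Math.} 105, 843--854.

\bibitem{H85} R. Holley (1985). Rapid convergence to equilibrium in one dimensional stochastic Ising models. \emph{Ann. Probab.} 13, 72--89.

\bibitem{HS76} R. Holley and D. Stroock (1976). $L_2$ theory for the stochastic Ising model. \emph{Z. Wahrsch. Verw. Gebiete} 35, 87--101.

\bibitem{HS89} R. Holley and D. Stroock (1989). Uniform and $L^2$ convergence in one dimensional stochastic Ising models. \emph{Comm. Math. Phys.} 123, 85--93.

\bibitem{HF87} D. A. Huse and D. S. Fisher (1987). Dynamics of droplet fluctuations in pure and random Ising systems. \emph{Phys. Rev. B} 35, 6841--6846.

\bibitem{L85} T. M. Liggett (1985). \emph{Interacting Particle Systems}. Springer.

\bibitem{LY93} S. L. Lu and H.-T. Yau (1993). Spectral gap and logarithmic Sobolev inequality for Kawasaki and Glauber dynamics. \emph{Comm. Math. Phys.} 156, 399--433.

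\bibitem{M99} F. Martinelli (1999). Lectures on Glauber dynamics for discrete spin models. In \emph{Lectures on Probability Theory and Statistics (Saint-Flour, 1997)}, Lecture Notes in Math. 1717, 93--191. Springer.

\bibitem{MO1} F. Martinelli and E. Olivieri (1994). Approach to equilibrium of Glauber dynamics in the one phase region. I. The attractive case. \emph{Comm. Math. Phys.} 161, 447--486.

\bibitem{MO2} F. Martinelli and E. Olivieri (1994). Approach to equilibrium of Glauber dynamics in the one phase region. II. The general case. \emph{Comm. Math. Phys.} 161, 487--514.

\bibitem{MOS} F. Martinelli, E. Olivieri and R. H. Schonmann (1994). For 2-D lattice spin systems weak mixing implies strong mixing. \emph{Comm. Math. Phys.} 165, 33--47.

\bibitem{MS94} K. Marton and P. C. Shields (1994). The positive-divergence and blowing-up properties. \emph{Israel J. Math.} 86, 331--348.

\bibitem{SZ92} D. W. Stroock and B. Zegarli\'nski (1992). The logarithmic Sobolev inequality for discrete spin systems on a lattice. \emph{Comm. Math. Phys.} 149, 175--193.

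\end{thebibliography}

\end{document}
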